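\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{remark}
\newtheorem{setup}[thm]{}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\wB}{\widetilde{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}

\title[Canonical heights and gonality]{Canonical heights on elliptic curves
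over function fields of given gonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an elliptic curve with minimal discriminant $\Delta$ over the function field of a
complex curve of gonality $\gamma$, we show that every non-torsion point has canonical
height at least $c \deg \Delta / (\gamma^2 \log^4 2\gamma)$, with $c > 0$ an absolute
constant. The best exponent of $\gamma$, which we do not determine, is at least $1$.
The proof rests on an equidistribution theorem for the conjugates of a non-torsion point,
which holds down to the optimal scale and does not involve the degree of the point.
\end{abstract}

\maketitle

\section{Introduction}

The field of constants is $\C$ throughout.
Let $B$ be a smooth projective curve of genus $g$ and let $K = \C(B)$.
The {\it gonality} of $B$ is
$$\gamma := \min \{\deg \pi \, ; \ \pi : B \to \PP^1 \ \text{is non-constant}\}.$$
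Let $E$ be an elliptic curve over $K$, with minimal discriminant divisor $\Delta$ and
$j$-invariant $j : B \to \PP^1$. The {\it canonical height} of $P \in E(K)$ and,
when $j$ is non-constant, its {\it relative height} are
$$\hh(P) := \frac{1}{2} \lim_{n \to \infty} 4^{-n} \deg x(2^n P), \hskip 2pc
\eta = \eta(E, P) := \frac{\hh(P)}{\deg j},$$
where $x$ is a Weierstrass coordinate. A finite extension of $K$ does not change $\eta$.
We write $X \ll Y$ or $Y \gg X$ if $X \le C Y$ for an {\it absolute} constant $C > 0$.

Lang conjectured that the height of a non-torsion point is bounded below by a fixed
multiple of the size of the discriminant. Over function fields, the following is known by
the work of Hindry--Silverman and of Looper--Yap.

\begin{theorem}[cf.~\cite{HS}, \cite{LY}]\label{known}
Let $P \in E(K)$ be a non-torsion point.
\begin{itemize}
\item[(1)]
$\hh(P) \ge c(g) \deg \Delta$, where $c(g) > 0$ depends only on the genus.
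\item[(2)]
If $j$ is non-constant, then $\eta \ge c(\gamma)$, where $c(\gamma) > 0$ depends only on
the gonality.
\end{itemize}
\end{theorem}

The paper \cite{LY} treats abelian varieties of any dimension; see also \cite{GG} for
related uniformity results.

The gonality is the counterpart of the degree of a number field, so one would like to know
how fast $c(\gamma)$ decays. For torsion points the corresponding problem is solved: by
Abramovich \cite{Ab}, a point of order $n$ on a curve with non-constant $j$ forces
$\gamma \gg n^2$. Our main result says that the decay of $c(\gamma)$ lies between
linear and, up to logarithms, quadratic.

\begin{theorem}\label{ThA}
Let $B$ be a smooth projective curve of gonality $\gamma$, let $E$ be an elliptic curve
over $K = \C(B)$ and let $P \in E(K)$ be a non-torsion point. Then we have:
\begin{itemize}
\item[(1)]
$\displaystyle \hh(P) \gg \frac{\deg \Delta}{\gamma^2 \log^4 2\gamma}$.
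\item[(2)]
If $j$ is non-constant, then $\eta \gg \gamma^{-2} \log^{-4} 2\gamma$.
\item[(3)]
On the other hand, there are triples $(B, E, P)$ with $\gamma$ arbitrarily large and
$0 < \eta \ll \gamma^{-1}$.
\end{itemize}
\end{theorem}

The closest quantitative result that we know of is due to Silverman \cite{Si2}.
Applied over the field $\C(j)$, it gives $\eta \gg (\deg j)^{-2}$.
Up to logarithms, Theorem \ref{ThA} replaces $\deg j$ by the degree of an
{\it arbitrary} non-constant function on $B$. The bounds of \cite{HS}, and those of
Petsche \cite{Pe} over number fields, depend on the Szpiro ratio of $E$. This ratio is
unbounded already for $\gamma \le 2$: the Legendre curve whose parameter satisfies
$\lambda^2 - (1 + t^n - (t-1)^n)\lambda + t^n = 0$ has bad reduction only above
$t = 0, 1, \infty$.

The proof has three steps.
The {\it first} is algebraic. We compare $P$ with its images under $2$-isogenies and with
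$4P$, and deduce that the components of the multiplicative fibres met by $P$ are
equidistributed, with an error controlled by $\eta$ alone (Proposition \ref{cusp}).
Comparing a point with its images under isogenies is an idea of Dobrowolski \cite{Do} and
Laurent \cite{La}, and the Fourier analysis of local heights is that of \cite{HS}.

The {\it second} step carries this information from the singular fibres to the smooth
ones, along the Betti foliation (cf.~\cite{CGHX}, \cite{CDMZ}). The outcome is
Theorem \ref{ThB}: the conjugates of $P$ over the $j$-line are equidistributed in the
complex fibres down to the scale $\sqrt{\eta}$. The usual height--discrepancy
inequalities, such as the one of Baker--Petsche \cite{BP}, also cover torsion points and
so must contain a second term depending on the number of conjugates.
Theorem \ref{ThB} has no such term.

The gonality enters in the {\it third} step. As in Korevaar's eigenvalue bound \cite{Ko},
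a map $B \to \PP^1$ of small degree gives many small subsets of $B$ which a random
geodesic is slow to leave (see \cite{Ab} and \cite{EHK} for other arithmetic uses of this
principle). Many different geodesics then share both endpoints, and this gives approximate
linear relations among the Betti coordinates of $P$, much as for the random walks in
\cite{BFLM}. If $\eta$ were too small, Theorem \ref{ThB} would show that a positive
proportion of the torus satisfies too many such relations.

\begin{remark}
$ $
\begin{itemize}
\item[(1)]
Theorem \ref{ThA} falls short of the optimal dependence on $\gamma$: it only places the
exponent in the interval $[1, 2]$.
\item[(2)]
The scale in Theorem \ref{ThB} is optimal, and so is the dependence on the genus
which follows from it (Corollary \ref{genus} and Remark \ref{sharp}).
\end{itemize}
\end{remark}

The torsion case and Theorem \ref{ThA}(3) both point to the following:

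\begin{question}
Is $\eta \gg \gamma^{-1}$ for every non-torsion point?
\end{question}

\section{Proofs of the theorems}

Besides Theorem \ref{ThA}, this section establishes the three statements below.
Unless we say otherwise, $j$ is non-constant of degree $D$ and $P$ is non-torsion,
so that $\eta > 0$. We write $e(x) := \exp(2\pi i x)$.

Let $\HH$ be the upper half-plane, $\Gamma = \SL_2(\Z)$, and $F$ the standard fundamental
domain. Let $d\tau$ be the hyperbolic measure, scaled so that $F$ has mass $1$.
For $\tau \in \HH$ put $y = \Imm \tau$, and give $E_\tau := \C/(\Z + \tau\Z)$ the flat
metric $|dz|^2/y$ of area $1$. Thus $\zeta = z/\sqrt{y}$ is an isometric coordinate.

For $\tau$ outside a discrete set, there are exactly $D$ points $t \in B$ with
$j(t) = j(E_\tau)$. Their fibres $E_t$ are smooth, and each has two isomorphisms onto
$E_\tau$. Let $\nu_\tau$ be the probability measure on $E_\tau$ which gives mass $1/(2D)$
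to each of the $2D$ resulting images of the points $P(t)$.
For $s > 0$ let
$$\kappa_s(\zeta) := \frac{2}{\pi s^2} \log^+ \frac{s}{|\zeta|},$$
a probability density on the disc of radius $s$.

\begin{theorem}\label{ThB}
For every $s > 0$, we have
$$\int_F \| \nu_\tau * \kappa_s - 1 \|_{L^1(E_\tau)} \, d\tau \ \ll \ \frac{\sqrt{\eta}}{s}.$$
\end{theorem}

Extend $K$ so that $E$ is semistable. At a pole $v$ of $j$, of order $m_v$, we have the Tate
uniformization $E(K_v) = K_v^*/q^{\Z}$ with $v(q) = m_v$. It gives a homomorphism
$$r_v : E(K_v) \to \R/\Z, \hskip 1pc u \mapsto v(u)/m_v,$$
well defined up to sign. Set
$$c(n) := \sum_v \frac{m_v}{D} \cos (2\pi n \, r_v(P)).$$
These numbers do not depend on the extension.

\begin{proposition}\label{cusp}
$\displaystyle \sum_{n \ge 1} \frac{c(n)^2}{n^2} \le 45 \pi^2 \eta$.
\end{proposition}

\begin{corollary}\label{genus}
For every elliptic curve $E/K$ and every non-torsion $P \in E(K)$, we have
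$\hh(P) \gg \deg \Delta/(g+1)$.
\end{corollary}

\begin{setup}{\bf Local heights}\label{local}

We use the following facts from \cite[Chapter VI, \S\S 2, 4]{Si1}.
For $0 \ne Q \in E(K)$ one has $\hh(Q) = \sum_{v \in B} \lambda_v(Q)$, where:
\begin{itemize}
\item[(a)]
At a good place, $\lambda_v(Q) \ge 0$; and $\lambda_v(Q) \ge 1$ if $Q$ reduces to $0$.
\item[(b)]
At a multiplicative place,
$\lambda_v(Q) \ge \frac{1}{2} m_v \mathbf{B}(r_v(Q)) \ge -m_v/24$. Here
$\mathbf{B}(r) = \sum_{n \ge 1} \cos(2\pi n r)/(\pi^2 n^2)$
is the periodic second Bernoulli polynomial.
\item[(c)]
If $Q$ meets the identity component of the fibre at $v$, then
$\lambda_v(Q) \ge v(\Delta)/12$. At an additive place this applies to every nonzero
$Q \in 12 E(K)$.
\end{itemize}
\end{setup}

\begin{lemma}\label{pair}
Let $(E', P')$ be a second pair, over a possibly different field, with invariants $\eta'$
and $c'(n)$. If $\eta' \ne \eta$, then
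$$\sum_{n \ge 1} \frac{c(n) c'(n)}{n^2} \le 2\pi^2 (\eta + \eta').$$
\end{lemma}

\begin{proof}
Fix an elliptic curve $E_0/\C(t)$ with $j$-invariant $t$. Embed both fields into a finite
Galois extension $L$ of $\C(t)$, sending both $j$-invariants to $t$. Enlarging $L$, we may
assume that $E$ and $E'$ are isomorphic to $E_0$ over $L$, and that $E_0$ is semistable
over $L$. Thus $P, P' \in E_0(L)$.

The group $G = \Gal(L/\C(t))$ permutes the places above $\infty$ transitively. If $v$ is
one of them, then $c(n)$ is the mean of $\cos(2\pi n \, r_v(\sigma P))$ over
$\sigma \in G$, and similarly for $c'(n)$. By \ref{local}, every nonzero $Q \in E_0(L)$
satisfies
$$\eta(E_0, Q) \ge \frac{1}{2|G|} \sum_{\rho \in G} \mathbf{B}(r_v(\rho Q)).$$
The points $Q = \sigma P \pm \sigma' P'$ are nonzero, because $\eta \ne \eta'$.
Average the inequality over $\sigma, \sigma' \in G$ and the sign. The left side becomes
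$\eta + \eta'$ by the parallelogram law. The right side becomes
$\sum_n c(n)c'(n)/(2\pi^2 n^2)$.
\end{proof}

\begin{setup}{\bf Proof of Proposition \ref{cusp}}
\end{setup}

Put $I_k := \sum_{n \ge 1} c(n)c(kn)/n^2$. We may assume that $E$ is semistable and that
$E[2]$ is rational over $K$. Let $\varphi_i : E \to E_i$ ($i = 1, 2, 3$) be the quotients
by the subgroups of order $2$. Composing $\varphi_i$ with its dual gives $[2]$, so
$\varphi_i$ induces an isomorphism between the line bundles $\omega$ of invariant
differentials of the N\'eron models. Since $\deg j = 12 \deg \omega$ for semistable
curves, we get $\deg j(E_i) = D$. Also $\hh(\varphi_i P) = 2\hh(P)$.
Hence $\eta(E_i, \varphi_i P) = 2\eta$.

At a pole $v$ of $j$, the three subgroups are generated by $-1$ and $\pm\sqrt{q}$.
The first quotient is $K_v^*/q^{2\Z}$, via $u \mapsto u^2$, so it replaces
$(m_v, r_v(P))$ by $(2m_v, r_v(P))$. The other two are $K_v^*/(\pm\sqrt{q})^{\Z}$, via
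$u \mapsto u$, so they replace it by $(m_v/2, 2r_v(P))$. Therefore the coefficients
$c_i(n)$ of the pairs $(E_i, \varphi_i P)$ satisfy
$$c_1(n) + c_2(n) + c_3(n) = 2c(n) + c(2n).$$
Apply Lemma \ref{pair} to these three pairs and add; then apply it to $(E, 4P)$. We obtain
$$2I_1 + I_2 \le 18\pi^2\eta, \hskip 2pc I_4 \le 34\pi^2\eta.$$

Let $a = (c(n)/n)_{n \ge 1} \in \ell^2$, and let $V$ be the isometry of $\ell^2$ sending the
$n$-th basis vector to the $2n$-th. Then $\|a\|^2 = I_1$,
$\langle a, Va \rangle = I_2/2$ and $\langle a, V^2 a \rangle = I_4/4$. So
$$0 \le \|(1+V)^2 a\|^2 = 6I_1 + 4I_2 + \tfrac{1}{2} I_4.$$
It follows that $2I_1 \le 4(2I_1 + I_2) + \frac{1}{2}I_4 \le 89\pi^2\eta$.
This proves Proposition \ref{cusp}.

\par \vskip 1pc
{\it Our next goal, reached in $\ref{PfB}$, is Theorem $\ref{ThB}$. Since $\eta$ and
$\nu_\tau$ are unchanged by extension of $K$, we assume until then that $E$ is semistable.}

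\begin{setup}{\bf Betti coordinates}\label{betti}

Identify $E_\tau$ with $\T := \R^2/\Z^2$ by writing $z = b_1 + b_2\tau$.
The flat metric and its dual become
$$|b|_\tau^2 = |b_1 + b_2\tau|^2/y, \hskip 2pc
|n|_\tau^2 = |n_2 - n_1\tau|^2/y,$$
where $n \in \Z^2$ stands for the character $e(n \cdot b)$.
An element $\alpha \in \Gamma$ gives an isometry $E_\tau \to E_{\alpha\tau}$. On $\T$ it is
the matrix $\bar\alpha \in \Gamma$ obtained from $\alpha$ by changing the signs of the
off-diagonal entries. This defines an action of $\Gamma$ on $\HH \times \T$.
We integrate $\Gamma$-invariant functions against the probability measure
$\mathfrak{m} = d\tau \, db$ on $F \times \T$, and denote by $\mathcal{L}$ the resulting
$L^2$-space of invariant functions.

Let $B^\circ \subset B$ be the locus of good reduction. Let $\wB \to B^\circ$ be the
$\Gamma$-covering whose fibre at $t$ is the set of oriented bases of $H_1(E_t, \Z)$.
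It carries the holomorphic period map $p : \wB \to \HH$ and the smooth map
$b : \wB \to \T$ given by the coordinates of $P$. Both are $\Gamma$-equivariant.
By semistability, $B^\circ = j^{-1}(\C)$, so $p$ is proper of degree $2D$. Counting
multiplicities, the formula
$$\nu_\tau = \frac{1}{2D} \sum_{\xi \in p^{-1}(\tau)} \delta_{b(\xi)}$$
defines $\nu_\tau$ for all $\tau$, continuously.
The {\it Betti form} $\beta := b^*(db_1 \wedge db_2)$ descends to $B^\circ$.
\end{setup}

The first two assertions below are well known; for (2) compare \cite{CDMZ}.

\begin{lemma}\label{laplace}
Let $d^2\tau$ be the Euclidean area form on $\HH$.
\begin{itemize}
\item[(1)]
Where $\tau$ is a local coordinate on $\wB$ and $P$ is given by the holomorphic function
$z(\tau)$, we have $\beta = y^{-1} |z' - b_2|^2 \, d^2\tau$. In particular, $\beta \ge 0$.
\item[(2)]
$\int_{B^\circ} \beta \le \hh(P)$.
\item[(3)]
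For $0 \ne n \in \Z^2$, we have on $\wB$
$$2i \, \partial\bar\partial \big( |n|_\tau^{-2} \, e(-n \cdot b) \big)
= -4\pi^2 e(-n \cdot b) \, \beta.$$
\end{itemize}
\end{lemma}

\begin{proof}
(1) Take the wedge product of $(z' - b_2) \, d\tau = db_1 + \tau \, db_2$ with its conjugate
(here $d\tau$ is the differential).

(2) By \ref{local}, there are at most $k^2\hh(P) + D/24$ points $t \in B^\circ$ with
$kP(t) = 0$. Take finitely many disjoint open subsets of $B^\circ$, each mapped
diffeomorphically onto a square by a branch of $b$. Their union $U$ contains
$k^2 \int_U \beta + O(k)$ such points. So $\int_U \beta \le \hh(P)$. Such unions exhaust
the set $\{\beta \ne 0\}$ up to measure zero.

(3) By $\Gamma$-equivariance we may assume $n = (0, \ell)$, so that
$|n|_\tau^{-2} = y/\ell^2$. By continuity we may assume that $\tau$ is a local coordinate.
Both $y$ and $yb_2 = \Imm z$ are harmonic. Hence, for any smooth $f$, the Euclidean
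Laplacian of $y f(b_2)$ is
$$y f''(b_2) \, |\nabla b_2|^2 = f''(b_2) \, y^{-1} |z' - b_2|^2.$$
Now take $f(r) = \ell^{-2} e(-\ell r)$.
\end{proof}

Write $\widehat{\nu}_\tau(n) = \int e(-n \cdot b) \, d\nu_\tau$, and define
$$u := -\sum_{n \ne 0} \frac{\widehat{\nu}_\tau(n)}{4\pi^2 |n|_\tau^2} \, e(n \cdot b),
\hskip 1.5pc
u_\infty := -\sum_{n \ne 0} \frac{c(\gcd(n_1, n_2))}{4\pi^2 |n|_\tau^2} \, e(n \cdot b).$$
Both series converge in $L^2(\T)$, locally uniformly in $\tau$, to real
$\Gamma$-invariant functions on $\HH \times \T$. On each fibre $E_\tau$, the function $u$
has mean zero and Laplacian $\nu_\tau - 1$. Set
$$w := u - u_\infty.$$

\begin{lemma}\label{L2}
$w \in \mathcal{L}$.
\end{lemma}

\begin{proof}
We show that $\|w(\tau, \cdot)\|_{L^2(\T)}$ is bounded as $y \to \infty$. In this proof the
$O$-constants may depend on $(E, P)$.

For large $y$, the set $p^{-1}(\tau)$ has $2m_v$ points lying over a neighbourhood of each
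pole $v$ of $j$. At these points the Tate period is $q = e(\tau)$, and $e(\pm z)$ is a Tate
coordinate of $P$. So
$$b_2 = \log|e(z)| / \log|q| = \pm r_v(P) + O(1/y).$$
Hence $\widehat{\nu}_\tau(0, \ell) - c(|\ell|) = O(|\ell|/y)$, and the Fourier coefficient of
$w$ at $(0, \ell)$ is $O(1/|\ell|)$. The remaining coefficients are controlled by
$$\sum_{n_1 \ne 0} |n|_\tau^{-4}
= O\Big( \sum_{n_1 \ne 0} \frac{y^2}{(|n_1| y)^3} \Big) = O(1/y). \qedhere$$
\end{proof}

For a function $f$ on $\HH \times \T$, let $Af(\tau, b)$ be the mean of $f(\tau', b)$ over
the hyperbolic disc $d(\tau, \tau') \le 1$. This is a self-adjoint Markov operator on
$\mathcal{L}$. The next lemma is standard.

\begin{lemma}\label{gap}
There is an absolute constant $\theta < 1$ such that $\|Af\| \le \theta \|f\|$ for all
$f \in \mathcal{L}$ of mean zero.
\end{lemma}

\begin{proof}
Fourier expansion in $b$ decomposes $\mathcal{L}$, compatibly with $A$, into
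$L^2(\Gamma \backslash \HH)$ and copies of $L^2(\Z \backslash \HH)$, one for each orbit
$\Gamma \cdot (0, \ell)$ with $\ell \ge 1$. Here $\Z$ acts by translations. Apart from the
constants, the Laplacian has spectrum in $[1/4, \infty)$ on these spaces: see
\cite[Theorem 11.4]{Iw} for the first, and use Hardy's inequality in $y$ for the others.
The operator $A$ is a function of the Laplacian, whose value at $\lambda$ is the mean over
the unit disc of the spherical function of eigenvalue $\lambda$ (cf.~\cite[\S 1.8]{Iw}).
For $\lambda \ge 1/4$, this is bounded in absolute value by its value at $1/4$, which is
less than $1$.
\end{proof}

The truncation used below is classical for elliptic equations with $L^1$ data
(cf.~\cite{St}).

\begin{lemma}\label{weak}
Let $w_0 \in \R$ be a median of $w$. Then, for every $t > 0$,
$$\mathfrak{m} \{ |w - w_0| \ge t \} \ll \eta/t.$$
\end{lemma}

\begin{proof}
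We first prove that
\begin{equation}\label{L1}
\| Aw - w \|_{L^1(\mathfrak{m})} \ll \eta.
\end{equation}
Let $w_n(\tau)$ be the Fourier coefficient of $w$ at $n \ne 0$. The function $|n|_\tau^{-2}$
is harmonic. So, pushing Lemma \ref{laplace}(3) forward by the proper map $p$, we get
$$2i \, \partial\bar\partial w_n = \frac{1}{2D} \, p_* \big( e(-n \cdot b) \beta \big).$$
By Green's formula, there is a fixed integrable radial kernel $G \ge 0$ of compact support
such that
$(Af - f)(\tau) = \int G(d(\tau, \cdot)) \, 2i \, \partial\bar\partial f$ for almost all
$\tau$, whenever $f$ is continuous on $\HH$ and $\partial\bar\partial f$ is a measure.
Hence, for almost all $\tau$, the function $(Aw - w)(\tau, \cdot)$ has the same Fourier
coefficients at all $n \ne 0$ as the positive measure
$$\frac{1}{2D} \, b_* \big( G(d(\tau, p(\cdot))) \, \beta \big)$$
on $\T$. Since this function has mean zero, its $L^1$-norm is at most twice the mass of the
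measure. Integrating over $\tau \in F$ and unfolding, we find that the left side of
\eqref{L1} is $\ll D^{-1} \int_{B^\circ} \beta$. So \eqref{L1} follows from
Lemma \ref{laplace}(2).

Now let $f := \min \{ (w - w_0)^+, t \}$. For any two points $X, X'$ we have
$$(f(X) - f(X'))^2 \le (f(X) - f(X'))(w(X) - w(X')).$$
Integrate this against the symmetric kernel of $A$, as we may by Lemma \ref{L2}. Using
\eqref{L1}, we get
$$\langle f, f - Af \rangle \le \langle f, w - Aw \rangle \ll t\eta.$$
By Lemma \ref{gap}, the variance of $f$ is $\ll t\eta$. Since $f$ vanishes on a set of
measure at least $1/2$, the number $\|f\|^2$ is at most twice the variance.
Thus $t^2 \, \mathfrak{m}\{w - w_0 \ge t\} \ll t\eta$. The same argument applies to $-w$.
\end{proof}

\begin{setup}{\bf Proof of Theorem \ref{ThB}}\label{PfB}
\end{setup}

Put $\delta := \sqrt{\eta}/s$. The integral in the theorem is at most $2$, so we may assume
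$\delta \le 1/2$. Let $k := \lceil 2/\delta \rceil \ge 4$. For $\tau \in F$ and a function
$f$ on $E_\tau$, set
$$Sf(\zeta) := \frac{1}{k} \sum_{\omega^k = 1} f(\zeta - s\omega) - f(\zeta).$$
The function $\psi(\zeta) := \frac{1}{2\pi k} \log |1 - s^k/\zeta^k|$ is integrable on $\C$,
with Laplacian $\frac{1}{k} \sum_\omega \delta_{s\omega} - \delta_0$. We have
$$\psi = \frac{s^2}{4} \kappa_s + \psi_1, \hskip 2pc
\psi_1(\zeta) = \frac{1}{2\pi k} \log |1 - (\zeta/s)^{\pm k}|,$$
where the sign is $+$ for $|\zeta| < s$ and $-$ for $|\zeta| > s$. For $0 \le r \le 1$, the
function $\log|1 - re^{i\phi}|$ of $\phi$ has mean zero and $L^1$-norm $\ll r$.
So $\int \psi_1 = 0$ and $\|\psi_1\|_1 \ll s^2/k$.

The functions $Su$ and $\nu_\tau * \psi - s^2/4$ on $E_\tau$ have the same Laplacian and
both have mean zero. Hence they are equal, that is,
\begin{equation}\label{three}
\nu_\tau * \kappa_s - 1 = \frac{4}{s^2} \big( Su_\infty + Sw - \nu_\tau * \psi_1 \big).
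\end{equation}
The left side has mean zero and is $\ge -1$. So its $L^1$-norm is at most twice the
integral of $\min\{1, |\nu_\tau * \kappa_s - 1|\}$. It therefore suffices to show that
$$\int_{F \times \T} \min \{1, |f|/s^2\} \, d\mathfrak{m} \ll \delta$$
for each of the three terms $f$ in the bracket of \eqref{three}.
For $\nu_\tau * \psi_1$ this is clear.

Consider $Su_\infty$. Since $\sum \omega = 0$, the operator $S$ multiplies $e(n \cdot b)$ by a
number of absolute value $\ll \min\{1, s^2 |n|_\tau^2\}$. Write $n = \ell n'$ with $n'$
primitive. Parseval's identity, followed by the unfolding of the sum over $n'$, gives
$$\begin{aligned}
\|Su_\infty\|_{L^2(\mathfrak{m})}^2
&\ll \sum_{\ell \ge 1} c(\ell)^2 \int_F \sum_{n'} \min\{s^4, |\ell n'|_\tau^{-4}\} \, d\tau \\
&\ll \sum_{\ell \ge 1} c(\ell)^2 \int_0^\infty \min\{s^4, y^2/\ell^4\} \, \frac{dy}{y^2}
= 2s^2 \sum_{\ell \ge 1} \frac{c(\ell)^2}{\ell^2}.
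\end{aligned}$$
By Proposition \ref{cusp} this is $\ll s^2\eta = s^4\delta^2$, as required.

Finally, put $W := |w - w_0|/s^2$. Since $S$ kills constants,
$$\min\{1, |Sw|/s^2\} \le
\frac{1}{k} \sum_\omega \min\{k, W(\cdot - s\omega)\} + \min\{k, W\}.$$
Translations in the fibres preserve $\mathfrak{m}$. So, by Lemma \ref{weak}, the integral of
the right side is
$$2 \int_0^k \mathfrak{m}\{W \ge t\} \, dt \ll \int_0^k \min\{1, \delta^2/t\} \, dt
\ll \delta^2 \log(1/\delta) \ll \delta.$$
This proves Theorem \ref{ThB}.

\par \vskip 1pc
We turn to Theorem \ref{ThA}. Since an extension of $K$ may increase the gonality,
we no longer assume that $E$ is semistable.

\begin{setup}{\bf The hyperbolic metric on $B$}\label{metric}

Define $\wB$, $p$, $b$ and $\beta$ as in \ref{betti}. Outside a discrete subset of $\HH$,
the map $p$ is an unramified covering of degree $2D$. Lemma \ref{laplace}(2) remains true,
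because a finite extension multiplies both sides by its degree.

The pullback by $p$ of the hyperbolic metric descends to a conformal metric on $B$ minus a
finite set, of area $\pi D/3$. Let $\mu$ be its area measure, scaled to have mass $1$.
Write $\beta$ as $\vartheta^2$ times the area form, with $\vartheta \ge 0$. By
Lemma \ref{laplace}, $\vartheta = \sqrt{y} \, |z' - b_2|$. This is the speed of $b$, in the
norm $|\cdot|_\tau$, along any path of unit speed in $\wB$. Moreover,
\begin{equation}\label{speed}
\int_B \vartheta \, d\mu \le \Big( \int_B \vartheta^2 \, d\mu \Big)^{1/2}
\le \eps := \sqrt{\eta}.
\end{equation}
\end{setup}

\begin{lemma}\label{pieces}
There is an absolute constant $0 < c_0 \le 1$ with the following property.
For every $R \ge 1$, there are finitely many disjoint Borel sets $U_i \subset B$, Borel
subsets $W_i \subset U_i$, and Lipschitz functions $f_i$ on $B$, equal to $1$ on $W_i$ and to
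$0$ outside $U_i$, such that
$$\sum_i \mu(W_i) \ge c_0, \hskip 1.5pc \mu(U_i) \ll \frac{\gamma R^2}{D}, \hskip 1.5pc
R^2 \sum_i \int_B |\nabla f_i|^2 \, d\mu \le \frac{c_0}{2}.$$
\end{lemma}

\begin{proof}
An annulus in the round sphere $\PP^1$ is a set
$\mathcal{A} = \{r_1 \le d(\cdot, a) < r_2\}$ with $0 \le r_1 < r_2$; put
$2\mathcal{A} = \{r_1/2 \le d(\cdot, a) < 2r_2\}$. We use the following theorem of
Grigor'yan--Netrusov--Yau \cite[Theorem 1.1]{GNY}. There is an absolute constant $c_0 > 0$
such that, for every non-atomic probability measure on the sphere and every $k \ge 1$, there
are annuli $\mathcal{A}_1, \dots, \mathcal{A}_k$ of measure at least $2c_0/k$ for which the
sets $2\mathcal{A}_i$ are disjoint.

Apply this to $\pi_*\mu$, where $\pi : B \to \PP^1$ has degree $\gamma$. Keep only the
indices for which $2\mathcal{A}_i$ has measure at most $2/k$; at least $k/2$ remain. Put
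$W_i = \pi^{-1}(\mathcal{A}_i)$ and $U_i = \pi^{-1}(2\mathcal{A}_i)$.
Consider the function on the sphere which is $1$ on $\mathcal{A}_i$, is $0$ outside
$2\mathcal{A}_i$, and is linear in the distance to the centre in between. Its Dirichlet
integral is $\ll 1$. Let $f_i$ be its pullback. The Dirichlet integral is conformally
invariant, so $\int |\nabla f_i|^2 \, d\mu \ll \gamma/D$.

The lemma follows on taking $k = \lfloor c' D/(\gamma R^2) \rfloor$ for a small absolute
constant $c' > 0$, provided that this integer is positive. If it is zero, then
$D \ll \gamma R^2$, and we take $U_1 = W_1 = B$ and $f_1 = 1$.
\end{proof}

For $b \in \T$, let $\|b\|$ be the Euclidean distance from $b$ to $0$. Let $\Gamma(M)$ be the
set of matrices in $\Gamma$ of operator norm at most $M$. It is well known that
$\#\Gamma(M) \ll M^2$. Put
$$\Phi(b; M, \rho) :=
\# \{ (\alpha, \alpha') \in \Gamma(M)^2 \, ; \ \|(\alpha - \alpha')b\| \le \rho \}.$$

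\begin{lemma}\label{count}
For $M \ge 2$ and $\rho > 0$, we have
$$\int_{\T} \Phi(b; M, \rho) \, db \ll M^2 + \rho M^2 \log^2 M + \rho^2 M^4.$$
\end{lemma}

\begin{proof}
The set $\{b \, ; \, \|(\alpha - \alpha')b\| \le \rho\}$ has measure at most $1$, $2\rho$ or
$\pi\rho^2$, according as $\alpha - \alpha'$ has rank $0$, $1$ or $2$. So we need only count
the pairs of rank $1$. For such a pair there are primitive vectors
$\mathbf{v}, \mathbf{w} \in \Z^2$ with $\alpha\mathbf{v} = \alpha'\mathbf{v} = \mathbf{w}$.
The matrices in $\Gamma$ which send $\mathbf{v}$ to $\mathbf{w}$ form an arithmetic
progression, whose difference has operator norm $|\mathbf{v}||\mathbf{w}|$. If two of them
lie in $\Gamma(M)$, then $|\mathbf{v}||\mathbf{w}| \le 2M$ and at most
$4M/(|\mathbf{v}||\mathbf{w}|)$ of them do. So the number of pairs of rank $1$ is
$$\ll M^2 \Big( \sum_{0 < |\mathbf{v}| \le 2M} |\mathbf{v}|^{-2} \Big)^2
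\ll M^2 \log^2 M. \qedhere$$
\end{proof}

\begin{setup}{\bf Proof of Theorem \ref{ThA}}\label{PfA}
\end{setup}

We begin with the assertion (2). Let $R \ge 2$ be a parameter, and put
$$T := e^{R/2}, \hskip 2pc N := \gamma R^2.$$
The constants $c_i$ and $C_i$ below are positive and absolute.

\begin{claim}\label{many}
There are constants $c_1$, $c_2$ and $C_1 \ge 1$ such that the set
$$Z := \{ b \in \T \, ; \ \Phi(b; C_1 T, C_1 T\eps) \ge c_2 T^4/N \}$$
satisfies $\int_{F_0} \nu_\tau(Z) \, d\tau \ge c_1$, where $F_0 \subset F$ is a fixed
compact set.
\end{claim}

\begin{proof}
Choose at random, each time uniformly, a point $\tau \in F$, a point
$\xi \in p^{-1}(\tau)$, and a point $\tau'$ in the hyperbolic disc of radius $R$ about
$\tau$. Almost surely, the geodesic ray from $\tau$ through $\tau'$ avoids the discrete set
in \ref{metric}. It then lifts to a path $(\xi_t)_{t \ge 0}$ in $\wB$ starting at $\xi$.
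Let $\xi'$ be the point of this path above $\tau'$. We use the same letters for the images
of these points in $B$.

The geodesic flow of $B$ is defined almost everywhere and preserves the Liouville measure.
So each $\xi_t$ has law $\mu$ on $B$, and so does $\xi'$.
Take $U_i$, $W_i$ and $f_i$ from Lemma \ref{pieces}, and consider three events:
\begin{itemize}
\item[(i)]
$\xi \in W_i$ and $\xi' \in U_i$ for some $i$.
\item[(ii)]
$\tau \in F_0$ and $\tau' \in \Gamma F_0$.
\item[(iii)]
$\int_0^\infty e^{-t/2} \vartheta(\xi_t) \, dt \le 16\eps/c_0$.
\end{itemize}
If $\xi \in W_i$ and $\xi' \notin U_i$, then
$1 = |f_i(\xi') - f_i(\xi)|^2 \le R \int_0^R |\nabla f_i|^2(\xi_t) \, dt$.
Thus, by Lemma \ref{pieces}, (i) has probability at least $c_0/2$.
Fix $F_0$ so large that (ii) fails with probability at most $c_0/8$. By \eqref{speed} and
Markov's inequality, (iii) fails with probability at most $c_0/8$. So the three events hold
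together with probability at least $c_0/4$.

Put $c_1 := c_0/8$. Call $\xi$ {\it good} if, given $\xi$, the three events hold together
with probability at least $c_1$. Then $\xi$ is good with probability at least $c_1$, and a
good $\xi$ lies above $F_0$. It remains to show that $b(\xi) \in Z$ for every good $\xi$.

Fix a good $\xi$, with $\xi \in W_i$ say. Call $(\sigma, \alpha) \in F_0 \times \Gamma$
{\it admissible} if $\tau' = \alpha^{-1}\sigma$ lies in the disc and satisfies (i)--(iii).
In that case put
$$\Xi(\sigma, \alpha) := \alpha\xi' \in p^{-1}(\sigma).$$
The disc has area $\gg T^2$, so
$$\int_{F_0} \# \{\alpha \, ; \ (\sigma, \alpha) \ \text{is admissible}\} \, d\sigma \gg T^2.$$
Every $\Xi(\sigma, \alpha)$ lies above $U_i$. The number of points of $p^{-1}(\sigma)$ above
$U_i$ has integral $2D\mu(U_i) \ll N$ over $\sigma \in F$. By the Cauchy--Schwarz inequality,
there is thus a $\sigma \in F_0$ for which
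\begin{equation}\label{collide}
\# \{ (\alpha, \alpha') \, ; \ \Xi(\sigma, \alpha) = \Xi(\sigma, \alpha') \} \gg T^4/N,
\end{equation}
where only admissible pairs are counted.

Let $(\sigma, \alpha)$ be admissible. Since $\tau, \sigma \in F_0$ and
$d(\alpha\tau, \sigma) \le R$, the matrix $\bar\alpha$ has norm $\ll T$.
For a fixed nonzero vector, the function $\log |\cdot|_\tau^2$ on $\HH$ is a Busemann
function, hence $1$-Lipschitz. So, by \ref{metric} and (iii), the distance from $b(\xi)$ to
$b(\xi')$ in the metric $|\cdot|_{\tau'}$ is at most
$$\int_0^{d(\tau, \tau')} e^{(R-t)/2} \vartheta(\xi_t) \, dt \ll T\eps.$$
The matrix $\bar\alpha$ carries $|\cdot|_{\tau'}$ to $|\cdot|_\sigma$, which is comparable to
the Euclidean norm. Hence
$$\| b(\Xi(\sigma, \alpha)) - \bar\alpha \, b(\xi) \| \ll T\eps.$$
Therefore every pair counted in \eqref{collide} satisfies
$\|(\bar\alpha - \bar\alpha') \, b(\xi)\| \ll T\eps$. This proves Claim \ref{many}.
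\end{proof}

We continue the proof of Theorem \ref{ThA}(2).
Take $s = C_2\eps$, with $C_2$ so large that the integral in Theorem \ref{ThB} is at most
$c_1/2$. Let $Z'$ be the Euclidean $C_3\eps$-neighbourhood of $Z$, where $C_3$ is chosen so
that $Z'$ contains the $s$-neighbourhood of $Z$ in $E_\tau$ for every $\tau \in F_0$.
For such $\tau$ we have $\int_{Z'} \nu_\tau * \kappa_s \ge \nu_\tau(Z)$.
So Claim \ref{many} and Theorem \ref{ThB} show that $Z'$ has area at least $c_1/2$.

The matrices $\alpha - \alpha'$ in the definition of $Z$ have norm at most $2C_1T$. Hence
$\Phi(b; C_1T, C_4T\eps) \ge c_2T^4/N$ for all $b \in Z'$. Now Lemma \ref{count}, together
with $R^2 \ll T$, gives
$$\frac{T^4}{N} \ll T^2 + \eps T^3 R^2 + \eps^2 T^6, \hskip 1pc \text{and so} \hskip 1pc
\frac{T^2}{N} \le C_5 \big( 1 + \eps T^2 + \eps^2 T^4 \big),$$
where we may assume $C_5 \ge 1$. Choose $R \ge 2$ with $e^R/R^2 = 3C_5\gamma$; then
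$R \ll \log 2\gamma$. For this choice $T^2/N = 3C_5$, which forces $\eps T^2 \ge 1$. Thus
$$\eta = \eps^2 \ge (3C_5\gamma R^2)^{-2} \gg \gamma^{-2} \log^{-4} 2\gamma.$$
This is the assertion (2).

For the assertion (1), we allow $j$ to be constant, with $D = 0$. Write
$\deg \Delta = d_a + d_m$, the sum of the contributions of the additive and of the
multiplicative places. Note that $d_m \le D$. Applying \ref{local} to $12P$, we get
$144\hh(P) \ge d_a/12 - d_m/24$. Hence
\begin{equation}\label{disc}
\deg \Delta \le 1728 \, \hh(P) + \tfrac{3}{2} D,
\end{equation}
and (1) follows from (2).

For the assertion (3), fix an elliptic curve $E/\C(t)$ with non-constant $j$-invariant and a
non-torsion point $Q \in E(\C(t))$. Choose $P_n$ with $nP_n = Q$, and let $\C(B_n)$ be its
field of definition. This field has degree at most $n^2$ over $\C(t)$. So $B_n$ has gonality
at most $n^2$, while $\eta(E, P_n) = \eta(E, Q)/n^2$. By (2), the gonality tends to infinity
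with $n$. The proof of Theorem \ref{ThA} is complete.

\begin{setup}{\bf Proof of Corollary \ref{genus}}\label{PfC}
\end{setup}

Put $d = \deg \Delta$. By \eqref{disc} we may assume that $j$ is non-constant.
If $s^2 \le 1/(4\pi D)$, then the support of $\nu_\tau * \kappa_s$ has area at most $1/2$,
so the integral in Theorem \ref{ThB} is at least $1$. Hence $\hh(P) = D\eta \gg 1$.
This settles the case $d \le 24g$.

When $d > 24g$ we repeat the argument of \cite{HS}. Let $n_a$ and $n_m$ be the numbers of
additive and multiplicative places. Szpiro's inequality
$d \le 6(2g - 2 + n_m + 2n_a)$ (cf.~\cite[Theorem 5.1]{HS}) and the bound $d_a \ge 2n_a$
give $n_m + d_a \ge d/12$. Thus $n_m^2/d + d_a \ge d/576$.
Put $L = 1152$ and $a_k = 1 - k/(L+1)$. If $mr = 0$ in $\R/\Z$, the positivity of the
Fej\'er kernel gives
$\sum_{k=1}^L a_k \mathbf{B}(kr) \ge L/(12m^2) - 1/12$.
Since $\sum_v 1/m_v \ge n_m^2/d$, the sum being over the multiplicative places,
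\ref{local} yields
$$\sum_{k=1}^L a_k \, \hh(12kP) \ge \frac{L}{24} \Big( \frac{n_m^2}{d} + d_a \Big)
- \frac{d}{24} \ge \frac{d}{24}.$$
So $\hh(P) \gg d$ in this case. This proves Corollary \ref{genus}.

\begin{remark}\label{sharp}
The points $P_n$ in \ref{PfA} satisfy $D\eta \ll 1$. By the first paragraph of \ref{PfC},
their conjugates are not equidistributed at a scale which is a small multiple of
$\sqrt{\eta}$. Further, $B_n \to \PP^1$ is unramified outside a fixed finite set, so
$g + 1 \ll n^2$ and $\hh(P_n) \ll \deg \Delta/(g+1)$. Thus neither the scale in
Theorem \ref{ThB} nor the factor $g + 1$ in Corollary \ref{genus} can be improved.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ab}
D. Abramovich, A linear lower bound on the gonality of modular curves,
Internat. Math. Res. Notices (1996), 1005--1011.

\bibitem{BP}
M. Baker and C. Petsche, Global discrepancy and small points on elliptic curves,
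Int. Math. Res. Not. (2005), 3791--3834.

\bibitem{BFLM}
J. Bourgain, A. Furman, E. Lindenstrauss and S. Mozes, Stationary measures and
equidistribution for orbits of nonabelian semigroups on the torus,
J. Amer. Math. Soc. \textbf{24} (2011), 231--280.

\bibitem{CGHX}
S. Cantat, Z. Gao, P. Habegger and J. Xie, The geometric Bogomolov conjecture,
Duke Math. J. \textbf{170} (2021), 247--277.

\bibitem{CDMZ}
P. Corvaja, J. Demeio, D. Masser and U. Zannier, On the torsion values for sections of an
elliptic scheme, J. Reine Angew. Math. \textbf{782} (2022), 1--41.

\bibitem{Do}
E. Dobrowolski, On a question of Lehmer and the number of irreducible factors of a
polynomial, Acta Arith. \textbf{34} (1979), 391--401.

\bibitem{EHK}
J. Ellenberg, C. Hall and E. Kowalski, Expander graphs, gonality, and variation of Galois
representations, Duke Math. J. \textbf{161} (2012), 1233--1275.

\bibitem{GG}
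Z. Gao and K. Gu, Uniformity in rational torsion and small points on abelian varieties,
arXiv:2608.22285.

\bibitem{GNY}
A. Grigor'yan, Y. Netrusov and S.-T. Yau, Eigenvalues of elliptic operators and geometric
applications, Surv. Differ. Geom. \textbf{9}, Int. Press, 2004, 147--217.

\bibitem{HS}
M. Hindry and J. H. Silverman, The canonical height and integral points on elliptic curves,
Invent. Math. \textbf{93} (1988), 419--450.

\bibitem{Iw}
H. Iwaniec, Spectral methods of automorphic forms, 2nd ed.,
Grad. Stud. Math. \textbf{53}, Amer. Math. Soc., 2002.

\bibitem{Ko}
N. Korevaar, Upper bounds for eigenvalues of conformal metrics,
J. Differential Geom. \textbf{37} (1993), 73--93.

\bibitem{La}
M. Laurent, Minoration de la hauteur de N\'eron--Tate, S\'eminaire de th\'eorie des nombres,
Paris 1981--82, Progr. Math. \textbf{38}, Birkh\"auser, 1983, 137--151.

\bibitem{LY}
N. Looper and J. W. Yap, Uniform boundedness of small points on abelian varieties over
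function fields, arXiv:2603.23396.

\bibitem{Pe}
C. Petsche, Small rational points on elliptic curves over number fields,
New York J. Math. \textbf{12} (2006), 257--268.

\bibitem{Si1}
J. H. Silverman, Advanced topics in the arithmetic of elliptic curves,
Grad. Texts in Math. \textbf{151}, Springer, 1994.

\bibitem{Si2}
J. H. Silverman, A Lehmer-type lower bound for the canonical height on elliptic curves over
function fields, arXiv:2402.14771.

\bibitem{St}
G. Stampacchia, Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre
\`a coefficients discontinus, Ann. Inst. Fourier \textbf{15} (1965), 189--258.

\end{thebibliography}

\end{document}
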